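\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\pt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\EOS}{\mathfrak E}
\newcommand{\sP}{\mathsf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\sg}{\mathsf g}
\newcommand{\sT}{\mathsf T}
\newcommand{\bA}{\mathbb A}

\title[The free boundary Euler equations for liquids and gases]{The free boundary Euler equations for liquids and gases: well-posedness uniformly in the equation of state}
\author{Claude}
\date{Autonomous unpublished manuscript}

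\begin{document}

\begin{abstract}
We prove local existence and uniqueness for the three-dimensional Euler equations with a vacuum free boundary, for a class of barotropic equations of state which contains compressible liquids, the incompressible liquid, and gases with non-polytropic pressure laws. The time of existence and the bounds are uniform over the class, and solutions depend continuously on the equation of state. In particular, every smooth motion of a gas in a physical vacuum is, on each compact interval of its lifespan, a limit of motions of liquids whose boundary density tends to zero. We also identify the boundary layer which forms in this limit. The proof rests on one energy, weighted by the pressure, in which no boundary integral appears.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider a body of ideal barotropic fluid which occupies a bounded region $\Omega(t)\subset\mathbb R^3$ and is surrounded by vacuum. Its velocity $u$, density $\rho$, and pressure $p$ satisfy
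\begin{align}
&\rho(\pt u+u\cdot\nabla u)+\nabla p=0,\qquad \pt\rho+\dive(\rho u)=0 &&\text{in }\Omega(t),\label{Euler1}\\
&p=0,\qquad \mathcal V=u\cdot n &&\text{on }\partial\Omega(t),\label{Euler2}
\end{align}
where $n$ is the outward unit normal and $\mathcal V$ is the normal velocity of the boundary. We write the equation of state as $\rho=\varrho(p)$. The standard example \cite{CF} is
\begin{equation}
p=K_1\rho^\gamma-K_2,\qquad \gamma>1,\label{Tait}
\end{equation}
which describes a liquid if $K_2>0$ and a gas if $K_2=0$. A constant function $\varrho$ describes an incompressible liquid. In terms of the enthalpy $h=\int_0^p d\tilde p/\varrho(\tilde p)$, we impose
\begin{equation}
-\frac{\partial h}{\partial n}\geq c>0\qquad\text{on }\partial\Omega(t).\label{sign}
\end{equation}
This is the Rayleigh--Taylor sign condition for a liquid (see \cite{E}) and the physical vacuum condition for a gas.

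The three cases have been studied by different methods. For incompressible liquids, we refer to \cite{W,CL,L1,CS1} and, at low regularity, to \cite{IPTT}. For compressible liquids, local existence is due to Lindblad \cite{L2}, and other proofs were given in \cite{T,CHS}. Lindblad and Luo \cite{LL} obtained estimates uniform in the sound speed and justified the incompressible limit. Recently, T.~Luo and R.~Zhang \cite{LZ} proved Hadamard well-posedness with velocity in $H^r$, $r>3$. These works use that the density is bounded from below. For a gas, the acoustic equation degenerates at the boundary. A priori estimates were found in \cite{CLS}, and well-posedness was proved by Coutand and Shkoller \cite{CS2}, Jang and Masmoudi \cite{JM}, and Ifrim and Tataru \cite{IT}. They treat the law $p=K_1\rho^\gamma$, for which the squared sound speed is a constant multiple of $h$. The starting point of the present paper is the work of Li \cite{Li}, who showed that weighted norms of the type used for gases also yield a priori estimates for the liquid \eqref{Tait} with $K_2$ fixed.

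It is then natural to ask whether these are parts of a single theory, and in particular whether a gas is the limit of liquids as $K_2\to0$. We show that this is so. Let
\[
s(p)=\frac{p\varrho'(p)}{\varrho(p)}
\]
be the reciprocal of the local adiabatic exponent. Our only assumption on $\varrho\in C^\infty((0,\infty);(0,\infty))$ is that
\begin{equation}
0\leq s\leq\frac1{\gamma_0},\qquad |(p\partial_p)^js|\leq C_js\quad(j\geq1),\label{class}
\end{equation}
for some $\gamma_0>1$ and constants $C_j$. For \eqref{Tait} we have $s=\gamma^{-1}p/(p+K_2)$, so \eqref{class} holds with the same constants for all $K_1>0$, $K_2\geq0$, and $\gamma\geq\gamma_0$. It holds for the incompressible liquid, where $s=0$, and for any finite sum of polytropic pressures with exponents above one. It also allows laws with no limiting exponent at vacuum, such as $s=\frac12+\frac14\sin\log p$.

We prove that \eqref{Euler1}--\eqref{Euler2} is locally uniquely solvable, with a lifespan and bounds which depend on $\varrho$ only through the constants in \eqref{class}. We also prove that any solution can be approximated, on the whole interval on which it is given, by solutions for any sequence of laws in the class converging to $\varrho$. To our knowledge, the existence theorem for general gas laws, the uniformity in the boundary density, and the limit from liquids to gases are new. The proof does not use any of the earlier existence theorems. We assume that the pressure is positive inside the fluid, and we make no attempt to minimize the number of derivatives. Thus our results do not contain those of \cite{IPTT,IT,LZ}.

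The first difficulty is that estimates in the usual Sobolev spaces cannot be uniform. Indeed,
\begin{equation}
\dive u=-s(p)\,(\pt+u\cdot\nabla)\log p.\label{divu}
\end{equation}
The right side vanishes on the boundary of a liquid, but in general not on the boundary of a gas. Hence $\nabla u$ develops a boundary layer of amplitude one as $K_2\to0$, and no $H^r$ norm with $r>5/2$ stays bounded. We therefore work with Lipschitz flow maps whose gradients are smooth only with respect to time and to vector fields tangent to the boundary. Such conormal spaces are familiar from the inviscid limit; see \cite{MR}.

The second difficulty is to find an energy which does not distinguish the three cases. Li splits $\rho_0^\gamma$ into a part which vanishes like the distance to the boundary and a part which is bounded from below. The first part yields a weighted gradient, through the div-curl identity used in \cite{CLS}, and the second yields a boundary energy. The Hardy inequality and a duality estimate then handle half a derivative. We keep these tools, but take the vanishing part to be the pressure itself. The remaining part is constant and drops out, together with all boundary integrals. The resulting energy controls the highest derivatives of $p$ only with the weight $s$, which may vanish. For this reason we correct the usual multiplier so that its divergence is exactly a derivative of the Jacobian, in the spirit of the divergence-preserving derivatives of \cite{L1}.

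The third difficulty is that the compatibility conditions on the data change with the equation of state. We avoid solving them by allowing the mass of a particle to be a prescribed function of time. A solution for one law is then automatically a solution for any other law, with a suitable mass. Switching off the time dependence of the mass produces well-prepared data, much as in the optimal balance method \cite{GMO}. The same device reduces existence to the case in which $s$ is bounded from below. There we use the transport of vorticity to make the system coercive, following an idea common to \cite{CS2,JM}.

Section~\ref{sec2} contains the Lagrangian formulation, the main results, and the a priori estimate, Proposition~\ref{Papriori}. That estimate is proved in Sections~\ref{sec3}--\ref{sec6}, and uniqueness in Section~\ref{sec7}. Solutions are constructed in Sections~\ref{sec8}--\ref{sec9}, and Section~\ref{sec10} treats the dependence on the equation of state. The weighted inequalities are proved in Appendix~\ref{secA}.

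\section{Lagrangian formulation and the main results}\label{sec2}

\subsection{The equation of state}
Multiplying $p$ and $\rho$ by the same constant does not change $u$ or $h$, and allows us to normalize $\varrho(1)=1$. We fix $\gamma_0$ and $(C_j)$, and denote by $\EOS$ the set of normalized laws satisfying \eqref{class}. Convergence in $\EOS$ means pointwise convergence on $(0,\infty)$. By \eqref{class}, either $s\equiv0$ or $s>0$ everywhere. In addition, $s$ and $\varrho$ take comparable values at comparable pressures.

Let $\gamma_0'=\gamma_0/(\gamma_0-1)$. For $\tilde p\leq p$ we have $(\tilde p/p)^{1/\gamma_0}\leq\varrho(\tilde p)/\varrho(p)\leq1$. Hence $p/\varrho(p)\leq h\leq\gamma_0'p/\varrho(p)$, and $p\mapsto h$ is a bijection of $(0,\infty)$. We write
\[
p=\sP(h),\qquad \rho=\sR(h)=\sP'(h),\qquad \sg(h)=\frac{h\sR(h)}{\sP(h)}\in[1,\gamma_0'].
\]
Then
\begin{equation}
h\partial_h\log\sP=\sg,\qquad h\partial_h\log\sR=s\sg,\qquad h\partial_h\sg=\sg(1+s\sg-\sg).\label{symbols}
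\end{equation}
Consequently, for $j\geq1$, the function $(h\partial_h)^j\log\sP$ is bounded and $(h\partial_h)^j\log\sR=O(s)$, uniformly over $\EOS$. If $\varrho_n\to\varrho$ in $\EOS$, then $\sP_n\to\sP$ and $\sR_n\to\sR$ locally uniformly on $(0,\infty)$, by dominated convergence.

\subsection{The reference domain and notations}
Let $\Omega\subset\mathbb R^3$ be a bounded domain with smooth boundary $\Gamma$. We fix $d\in C^\infty(\bar\Omega)$ with $0<d\leq1$ in $\Omega$, equal to the distance to $\Gamma$ in a collar $\{d<d_0\}\cong\Gamma\times(0,d_0)$. The spatial gradient is denoted by $D=(\partial_1,\partial_2,\partial_3)$, and repeated indices are summed. Our weights are
\[
p_*=\sP(d),\qquad \rho_*=\sR(d).
\]
Uniformly over $\EOS$, they satisfy
\begin{equation}
p_*\approx d\rho_*,\qquad d^{1/(\gamma_0-1)}\les\rho_*\leq1.\label{weights}
\end{equation}

The letter $Z$ stands for any of the vector fields
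\[
\pt,\qquad (Dd\times D)_i,\qquad d\,\partial_i\qquad(i=1,2,3),
\]
and $Z^\alpha$ for a product of $|\alpha|$ of them. We use the pointwise notation
\[
|f|_k=\sum_{|\alpha|\leq k}|Z^\alpha f|.
\]
For a compact time interval $I$, let $\cA$ be the Fr\'echet algebra of smooth functions on $I\times\Omega$ for which every $|f|_k$ is bounded. Note that $Z\log d$ is smooth on $\bar\Omega$. Hence $Z\log p_*$ and $Z\log\rho_*$ are bounded in $\cA$ uniformly over $\EOS$. Also, $|Df|_k\approx\sum_{|\alpha|\leq k}|DZ^\alpha f|$ and $d|Df|_k\les|f|_{k+1}$. With $\partial_N=Dd\cdot D$, we have
\begin{equation}
Df=Dd\,\partial_Nf+\sT f,\qquad \sT f=(1-|Dd|^2)Df-Dd\times(Dd\times Df).\label{split}
\end{equation}
The components of $\sT$ are combinations of the spatial fields $Z$ with coefficients in $C^\infty(\bar\Omega)$.

We fix an integer $\ell\geq1/(2\gamma_0-2)$ and set
\[
X_j=L^2(\Omega;\rho_*^{1-j/\ell}\,dx)\quad(0\leq j\leq\ell),\qquad X_{\ell+1}=L^\infty(\Omega),\qquad m_0=4\ell+13.
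\]
Finally, $Y=L^2(\Omega;p_*\,dx)$ and $\|f\|_*^2=\|f\|_{X_0}^2+\|Df\|_Y^2$.

\subsection{Lagrangian formulation}
Let $\eta(t,\cdot)\colon\Omega\to\Omega(t)$ be the flow map, and let
\[
v=\pt\eta,\qquad A=[D\eta]^{-1},\qquad J=\det D\eta,\qquad a=JA.
\]
From now on, $h$ and $p=\sP(h)$ are regarded as functions of the Lagrangian variables, and $s=s(p)$. We write $\nabla_i=A^k_i\partial_k$, and $\dive_\eta$, $\curl_\eta$ for the associated divergence and curl. The system \eqref{Euler1}--\eqref{Euler2} becomes
\begin{equation}
\pt^2\eta+\nabla h=0,\qquad \sR(h)J=\rho_0:=\rho_*\mu,\label{Lag}
\end{equation}
with $h=0$ on $\Gamma$. Here $\mu>0$ is independent of time and is determined by the data. The first equation may also be written as
\begin{equation}
\rho_0\pt^2\eta^i+a^k_i\partial_kp=0.\label{mom}
\end{equation}
In the proofs, we allow $\mu$ to be any given function of $(t,x)$ with $\log\mu\in\cA$. We then refer to \eqref{Lag} as \emph{the problem $(\varrho,\mu)$}. \emph{The Euler equations} are the case $\pt\mu=0$.

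We call a pair $(\eta,h)$ \emph{regular} on $I$ if $J>0$, $h>0$, and $\eta$, $D\eta$, $\log J$, $\log(h/d)$ belong to $\cA$. Its size is measured by
\[
K_m(t)=\sum_{|\alpha|\leq m}\big\|Z^\alpha\big(\eta,D\eta,\log J,\log(h/d)\big)(t)\big\|_{L^\infty(\Omega)}.
\]
These notions do not involve $\varrho$. By \eqref{symbols}, $K_m$ also controls $|\log(p/p_*)|_m$ and $|\log(\sR(h)/\rho_*)|_m$. Conversely, $|\log(p/p_*)|_m$ controls $|\log(h/d)|_m$. All of this is uniform over $\EOS$.

For a regular solution, every $Z^\alpha\eta$ is Lipschitz on $\bar\Omega$. Thus the free surface is $C^\infty$, the velocity and $\nabla h$ are Lipschitz, and $h\approx d$ is the condition \eqref{sign}. The Lagrangian equations do not require $\eta(t)$ to be injective; see Remark~\ref{Rinj}.

\subsection{The Jacobian and cofactor matrix}
Let $\{f_1,f_2,f_3\}=Df_1\cdot(Df_2\times Df_3)$. Then
\begin{equation}
\begin{gathered}
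J=\{\eta^1,\eta^2,\eta^3\},\qquad a^k_i\partial_kf=\tfrac12\epsilon_{ijl}\{f,\eta^j,\eta^l\},\\
\{f_1,f_2,f_3\}=\dive(f_1\,Df_2\times Df_3).
\end{gathered}\label{bracket}
\end{equation}
In particular, the Piola identity $\partial_ka^k_i=0$ holds. With $\hat Z=Z+\dive Z$, we have the exact Leibniz rule
\begin{equation}
\hat Z\{f_1,f_2,f_3\}=\{Zf_1,f_2,f_3\}+\{f_1,Zf_2,f_3\}+\{f_1,f_2,Zf_3\}.\label{Leibniz}
\end{equation}
For every vector field $w$,
\begin{equation}
\curl_\eta w=J^{-1}D\eta\,(Dw^i\times D\eta^i).\label{curl}
\end{equation}
Since $\curl_\eta\pt v=0$, every solution of \eqref{Lag} satisfies the Cauchy invariance
\begin{equation}
Dv^i\times D\eta^i=\omega_0,\qquad\text{where }\omega_0=(Dv^i\times D\eta^i)|_{t=0}.\label{Cauchy}
\end{equation}

\subsection{The initial data}
We call $(\eta_0,v_0,h_0)$ \emph{admissible} if it is the value of $(\tilde\eta,\pt\tilde\eta,\tilde h)$ at $t=0$, for some regular pair $(\tilde\eta,\tilde h)$ which satisfies \eqref{Lag} to infinite order at $t=0$. This is clearly necessary for a regular solution to exist. By Borel's lemma, it means that the time derivatives at $t=0$, computed from the equations, satisfy $K_m(0)<\infty$ for all $m$.

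Suppose that $\eta_0$, $v_0$, $\log\det D\eta_0$, and $\log(h_0/d)$ belong to $C^\infty(\bar\Omega)$; we then say that the data are \emph{smooth}. For a polytropic gas, smooth data are always admissible, since $\pt\log h=-(\gamma-1)\dive_\eta v$. For the liquid \eqref{Tait}, they are admissible exactly when the usual compatibility conditions $\pt^jh|_\Gamma=0$ hold. For an incompressible liquid, they are admissible when $\dive_{\eta_0}v_0=0$ and $h_0$ is the associated pressure; the higher time derivatives are then found from Dirichlet problems, as in \cite[Section~2]{L1}. Proposition~\ref{Pdata} shows that there are many admissible data for every compressible law.

\subsection{Main results}

\begin{Theorem}\label{T1}
Let $\varrho\in\EOS$, and let $(\eta_0,v_0,h_0)$ be admissible. Then the Euler equations have a unique regular solution with these data on an interval $[0,T]$, and
\[
\sup_{t\in[0,T]}K_m(t)\leq M_m\qquad(m\geq m_0).
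\]
Here $T>0$ depends only on $\Omega$, the constants in \eqref{class}, and an upper bound for $K_{2m_0}(0)$. The constant $M_m$ depends in addition on $m$ and on an upper bound for $K_{2m}(0)$. The solution can be continued as long as $K_{m_0}$ stays bounded.
\end{Theorem}

We say that regular pairs $(\eta^n,h^n)$ \emph{converge boundedly} to $(\eta,h)$ on $I$ if they converge pointwise and $\sup_n\sup_IK^n_m<\infty$ for every $m$. By the Arzel\`a--Ascoli theorem, all $Z^\alpha\eta^n$ and $Z^\alpha h^n$ then converge uniformly on $I\times\bar\Omega$. In particular, the free surfaces converge in $C^\infty$.

\begin{Theorem}\label{T2}
Let $\varrho_n\to\varrho$ in $\EOS$, and let $(\eta,h)$ be a regular solution of the Euler equations for $\varrho$ on an arbitrary interval $[0,T]$.
\begin{enumerate}
\item For large $n$ there are admissible data for $\varrho_n$ which converge pointwise to the data of $(\eta,h)$ and satisfy $\sup_nK^n_m(0)<\infty$ for all $m$.
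\item For any such data and all large $n$, the solutions $(\eta^n,h^n)$ exist on $[0,T]$ and converge boundedly to $(\eta,h)$. Moreover,
\begin{equation}
\dive_{\eta^n}v^n+s_n(p^n)\,\pt\log p\to0\qquad\text{uniformly on }[0,T]\times\Omega.\label{layer}
\end{equation}
\end{enumerate}
\end{Theorem}

We apply this to the normalized laws \eqref{Tait}, namely $\varrho_{\gamma,B}(p)=((p+B)/(1+B))^{1/\gamma}$, and use \eqref{divu}.

\begin{Corollary}\label{C1}
\textup{(1)} Every regular solution on $[0,T]$ for the gas $p=\rho^\gamma$ is a bounded limit of solutions for the liquids $\varrho_{\gamma,B_n}$, for any sequence $B_n\to0^+$. These satisfy
\[
\dive_{\eta^n}v^n-\frac{p^n}{p^n+B_n}\dive_\eta v\to0\qquad\text{uniformly on }[0,T]\times\Omega.
\]
\textup{(2)} Every regular incompressible solution on $[0,T]$ is a bounded limit of solutions for the liquids $\varrho_{\gamma,B_n}$ with $B_n\to\infty$. It is also a bounded limit of solutions for the gases $p=\rho^{\gamma_n}$ with $\gamma_n\to\infty$.
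\end{Corollary}

In part (1), the pair $(\eta^n,v^n)$ does not converge in $C^1(\bar\Omega)$ unless $\dive_\eta v$ vanishes on $\Gamma$. Thus the Lipschitz bound in Theorem~\ref{T1} cannot be improved to a uniform modulus of continuity for the gradients.

\begin{Proposition}\label{Pdata}
Let $\varrho\in\EOS$ be nonconstant. Any smooth data are the limit, uniformly on $\bar\Omega$ and in $C^\infty_{\rm loc}(\Omega)$, of admissible data for the Euler equations with the law $\varrho$.
\end{Proposition}

\begin{Remark}\label{Rinj}
For a regular pair, $|\eta(x)-\eta(x')|\geq c|x-x'|$ whenever $|x-x'|\leq c$, where $c>0$ depends only on $K_1$. To see this in collar coordinates, note that the two tangential columns of $D\eta$ are Lipschitz and that the determinant is linear in the third. Hence the average of $D\eta$ over a short segment has determinant bounded from below. Away from $\Gamma$, the whole matrix $D\eta$ is Lipschitz. It follows that injectivity on $\bar\Omega$ persists for a short time, and that in Theorem~\ref{T2} it passes from $\eta$ to $\eta^n$ for large $n$. We thus obtain solutions of \eqref{Euler1}--\eqref{Euler2}.
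\end{Remark}

All of these results rest on the following a priori estimate.

\begin{Proposition}\label{Papriori}
Let $\varrho\in\EOS$ and $m\geq m_0$. Let $(\eta,h)$ be a regular solution of the problem $(\varrho,\mu)$ on $[0,T]$ such that
\[
T\leq K,\qquad \sup_{[0,T]}K_m\leq K,\qquad K_{2m}(0)\leq K,\qquad |\log\mu|_{2m}\leq K.
\]
Then $\sup_{[0,T]}K_{m+1}\leq M$, where $M$ depends only on $m$, $K$, $\Omega$, and the constants in \eqref{class}.
\end{Proposition}

In Sections~\ref{sec3}--\ref{sec6}, we work under these hypotheses, and the constants in $\les$ and $O(\cdot)$ have the same dependence as $M$. We set
\[
N=2m-6,\qquad G_k=|D\eta|_k+\frac{|p|_k}{p_*}+\frac{|Dp|_k}{\rho_*},\qquad \kappa=\frac{Js}{p}.
\]
Then $|D\eta|\approx1$, $J\approx1$, $p\approx p_*$, and $G_{m-1}\les1$. In a product of total order at most $N+1$, every factor except the highest has order at most $m-3$. Such factors, and one further derivative of them, are controlled by $G_{m-1}$. We use this without further comment. Throughout, we write
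\[
w=Z^\alpha\eta,\qquad q=Z^\alpha p,\qquad 1\leq k=|\alpha|\leq N.
\]
Integrations by parts are performed on $\{d>\epsilon\}$, and the boundary terms vanish as $\epsilon\to0$ because they carry a factor $p_*$.

\section{Curl and divergence estimates}\label{sec3}

\begin{Lemma}\label{Lcurl}
Let $e=\dive_\eta w+sq/p$. Then
\begin{gather}
|\pt\curl_\eta w|\les|D\eta|_k,\label{curlest}\\
|e|\les G_{k-1},\qquad |\pt e|\les|D\eta|_k+s|p|_k/p_*,\label{divest}\\
\pt\hat Z^\alpha J=-\kappa\,\pt q+\pt\hat Z^\alpha\mu+O(s|p|_k/p_*).\label{Jest}
\end{gather}
\end{Lemma}

\begin{proof}
We apply $Z^\alpha$ to \eqref{Cauchy}. Apart from $D\pt w^i\times D\eta^i$, every term on the left contains at most $k$ fields $Z$ on each factor $D\eta$, since $\pt$ is one of these fields. The right side is bounded by the data. Hence $|\curl_\eta\pt w|\les|D\eta|_k$ by \eqref{curl}. As $\pt A$ is bounded, \eqref{curlest} follows.

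Next, the second equation in \eqref{Lag} reads $J=\mu\exp(-\Sigma)$, where $\Sigma=\log\varrho(p)-\log\varrho(p_*)$. For $|\beta|\geq1$, the chain rule gives
\begin{equation}
Z^\beta\Sigma=s\frac{Z^\beta p}{p}-Z^\beta\log\rho_*+\sum c(p)\prod_{i}\frac{Z^{\beta_i}p}{p}.\label{Sigma}
\end{equation}
Each product has at least two factors, with $|\beta_i|\geq1$ and $\sum|\beta_i|=|\beta|$. Each $c$ is a linear combination of the functions $(p\partial_p)^js$. By \eqref{class}, \eqref{symbols}, and $p\approx p_*$, the functions $\Sigma$, $Z^\beta\log\rho_*$, $c(p)$, and $\pt c(p)$ are all $O(s)$. Now
\[
e=Z^\alpha\log\mu+(\dive_\eta w-Z^\alpha\log J)+(sq/p-Z^\alpha\Sigma).
\]
The second term contains at most $k-1$ derivatives of each factor $D\eta$, and the third is given by \eqref{Sigma}. This proves \eqref{divest}.

Finally, we apply $\pt\hat Z^\alpha$ to $\mu\exp(-\Sigma)$. The terms in which no derivative falls on $\Sigma$ add up to $\exp(-\Sigma)\pt\hat Z^\alpha\mu=\pt\hat Z^\alpha\mu+O(s)$. The term in which all derivatives fall on one factor $\Sigma$ is $-J\pt Z^\alpha\Sigma=-\kappa\pt q+O(s|p|_k/p_*)$. The remaining terms are $O(s|p|_k/p_*)$ by \eqref{Sigma}.
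\end{proof}

\section{Normal derivative estimates}\label{sec4}

We apply $\hat Z^\alpha$ to \eqref{mom} and use \eqref{bracket}--\eqref{Leibniz}. This gives
\begin{equation}
\rho_0\pt^2w^i+a^l_i\partial_lq+(Lw)^i=\rho_*\,O(G_{k-1}+|v|_k),\qquad (Lw)^i=\epsilon_{ijl}\{p,w^j,\eta^l\}.\label{lin}
\end{equation}
The operator $L$ contains no derivative transversal to the boundary. Indeed, \eqref{split} implies
\[
Dp\times Df=\partial_Np\,(Dd\times Df)+d^{-1}\sT p\times(d\,Df).
\]
Therefore
\begin{equation}
Lw=\rho_*\sum_Zc_ZZw,\qquad |c_Z|_1\les1,\label{Ltan}
\end{equation}
where the sum runs over the spatial fields $Z$.

\begin{Lemma}\label{Lnormal}
Let $X$ be any of $X_0,\dots,X_{\ell+1}$, and let $0\leq k\leq N-1$. Then
\[
\|G_k(t)\|_X\les1+\sup_{[0,t]}\big\||\eta|_{k+1}+|v|_{k+1}\big\|_X.
\]
\end{Lemma}

\begin{proof}
The case $k=0$ is clear, and we argue by induction. Let $H=|\eta|_{k+1}+|v|_{k+1}+G_{k-1}$. From \eqref{lin} and \eqref{Ltan} we get $|Dq|\les\rho_*H$. The Hardy inequality \eqref{Hardy1} then gives $\|q/p_*\|_X\les\|H\|_X$. By \eqref{divest}, the same bound holds for $\dive_\eta w$.

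By \eqref{split}, the matrix $\nabla w$ has rank at most one up to an error $O(|w|_1)$. For vectors $y,z$ we have $|y\otimes z|^2=(y\cdot z)^2+|y\times z|^2$. Consequently,
\[
|Dw|\les|\dive_\eta w|+|\curl_\eta w|+|w|_1.
\]
Integrating \eqref{curlest} in time and summing over $\alpha$, we arrive at
\[
\|G_k(t)\|_X\les1+\|H(t)\|_X+\int_0^t\|G_k\|_X.
\]
The induction hypothesis and the Gronwall inequality complete the proof.
\end{proof}

\section{Energy estimates}\label{sec5}

We define
\[
E(t)=1+\sum_{|\alpha|\leq N}\int_\Omega\Big(\rho_*|Z^\alpha\eta|^2+\rho_*|Z^\alpha v|^2+p_*|DZ^\alpha\eta|^2+\frac{s}{p_*}|Z^\alpha p|^2\Big)
\]
and $\bar E(t)=\sup_{[0,t]}E$. Lemma~\ref{Lnormal} gives
\begin{equation}
\|G_{N-1}(t)\|_{X_0}^2\les\bar E(t).\label{GE}
\end{equation}

\begin{Lemma}\label{Lenergy}
We have $\bar E(T)\les1$.
\end{Lemma}

\begin{proof}
The terms of $E$ with $\alpha=0$ are bounded by hypothesis, so let $1\leq k=|\alpha|\leq N$.

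\smallskip\noindent\textit{The multiplier}:
By \eqref{Leibniz}, $\pt\hat Z^\alpha J$ is a sum of brackets $\{Z^{\beta_1}\eta^1,Z^{\beta_2}\eta^2,Z^{\beta_3}\eta^3\}$ of total order $k+1$. The three brackets with all derivatives on one entry add up to $\partial_l(a^l_i\pt w^i)$. We write each of the others as a divergence by \eqref{bracket}, leaving an entry of highest order undifferentiated. Since $a$ has a bounded inverse, we obtain
\begin{equation}
\pt\hat Z^\alpha J=\partial_l(a^l_iU^i),\qquad U=\pt w+R,\qquad R=\sum_{|\beta|\leq k}B_\beta Z^\beta\eta,\label{U}
\end{equation}
with matrices $B_\beta$ satisfying $|B_\beta|_1\les1$. In particular, $\|U\|_{X_0}^2+\|\pt R\|_{X_0}^2\les E$. We multiply \eqref{lin} by $U$ and use \eqref{GE} to get
\[
\underbrace{\int_\Omega\rho_0\pt^2w\cdot U}_{\cJ_1}
+\underbrace{\int_\Omega U^ia^l_i\partial_lq}_{\cJ_2}
+\underbrace{\int_\Omega\pt w\cdot Lw}_{\cJ_3}
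+\underbrace{\int_\Omega R\cdot Lw}_{\cJ_4}=O(\bar E).
\]

\smallskip\noindent\textit{Estimate of $\cJ_1$}:
Since $\pt^2w=\pt U-\pt R$ and $|\pt\rho_0|\les\rho_0$, we have
\[
\cJ_1=\frac12\frac d{dt}\int_\Omega\rho_0|U|^2+O(E).
\]

\smallskip\noindent\textit{Estimate of $\cJ_2$}:
We integrate by parts and use \eqref{U}, \eqref{Jest}, and $|\pt\kappa|\les\kappa$. This gives
\[
\cJ_2=-\int_\Omega q\,\pt\hat Z^\alpha J=\frac12\frac d{dt}\int_\Omega\kappa q^2-\int_\Omega q\,\pt\hat Z^\alpha\mu+O(E).
\]
In the term containing $\mu$, we integrate in time and move one field $Z$ from $q$ to $\mu$. Since $N+2\leq2m$, we obtain
\[
\Big|\int_0^t\!\int_\Omega q\,\pt\hat Z^\alpha\mu\Big|\les\sup_{[0,t]}\int_\Omega p_*G_{k-1}\les\bar E(t)^{1/2}.
\]

\smallskip\noindent\textit{Estimate of $\cJ_3$}:
For any Lipschitz vector field $z$, the identity \eqref{bracket} gives
\begin{equation}
\begin{split}
\int_\Omega z\cdot Lw=Q(z,w)&:=-\int_\Omega p\,\epsilon_{ijl}\{z^i,w^j,\eta^l\}\\
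&=\int_\Omega pJ\big(\nabla_jz^i\nabla_iw^j-\dive_\eta z\dive_\eta w\big).
\end{split}\label{Q}
\end{equation}
The form $Q$ is symmetric, and the time derivatives of its coefficients are $O(p_*)$. Hence $\cJ_3=\frac12\frac d{dt}Q(w,w)+O(E)$.

\smallskip\noindent\textit{Estimate of $\cJ_4$}:
By \eqref{Ltan} and Lemma~\ref{Ldual},
\[
|\cJ_4|\les\sum_{|\beta|\leq k}\|Z^\beta\eta\|_*\|w\|_*\les E.
\]

\smallskip\noindent\textit{Concluding the proof}:
Since $E(0)\les1$, integration in time yields
\begin{equation}
\int_\Omega\big(\rho_0|U|^2+\kappa q^2\big)+Q(w,w)\leq C\Big(\bar E(t)^{1/2}+\int_0^t\bar E\Big).\label{en}
\end{equation}
By \eqref{Q},
\[
Q(w,w)=\int_\Omega pJ\big(|\nabla w|^2-|\curl_\eta w|^2-|\dive_\eta w|^2\big).
\]
Since $\dive_\eta w=e-sq/p$ and $s\leq1/\gamma_0$, the Young inequality gives
\[
pJ|\dive_\eta w|^2\leq\gamma_0^{1/2}s\kappa q^2+Cp_*e^2\leq\gamma_0^{-1/2}\kappa q^2+Cp_*e^2.
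\]
As $\gamma_0>1$, it follows that
\begin{equation}
\int_\Omega\kappa q^2+Q(w,w)\geq c\int_\Omega\big(\kappa q^2+p_*|Dw|^2\big)-C\|\curl_\eta w\|_Y^2-C\|e\|_Y^2.\label{coercive}
\end{equation}
By Lemma~\ref{Lcurl} and the fundamental theorem of calculus,
\[
\|\curl_\eta w\|_Y^2+\|e\|_Y^2+\|R\|_{X_0}^2+\|w\|_{X_0}^2\les1+\int_0^tE.
\]
We insert these bounds into \eqref{en} and sum over $\alpha$. This gives $\bar E(t)\les\bar E(t)^{1/2}+\int_0^t\bar E$, and the Young and Gronwall inequalities finish the proof.
\end{proof}

\section{Concluding the proof of Proposition~\ref{Papriori}}\label{sec6}

Lemma~\ref{Lenergy} bounds $|\eta|_N$ in $X_0$. Lemma~\ref{Lnormal} shows that $\eta$ satisfies the hypothesis of Lemma~\ref{Lladder}. Hence $|\eta|_{N-4\ell-4}\les1$, and Lemma~\ref{Lnormal} with $X=L^\infty$ gives $G_{N-4\ell-6}\les1$. Since $m\geq m_0$, we have $N-4\ell-6\geq m+1$. As $J\approx1$ and $p\approx p_*$, we conclude that $K_{m+1}\les1$. \qed

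\section{Uniqueness}\label{sec7}

\begin{Lemma}\label{Lunique}
Two regular solutions of the problem $(\varrho,\mu)$ with the same data coincide.
\end{Lemma}

\begin{proof}
Let the solutions be $(\eta,h)$ and $(\bar\eta,\bar h)$, and now set $w=\eta-\bar\eta$ and $q=p-\bar p$. By a continuity argument, it suffices to show that they agree on a short interval $[0,\tau]$. There we have $|Dw|+|q|/p_*\les\tau$.

For $\theta\in[0,1]$, let $\eta_\theta=\bar\eta+\theta w$ and $p_\theta=\bar p+\theta q$. Let $\check a$, $\check L$, and $\check Q$ be the averages over $\theta$ of the quantities $a$, $L$, and $Q$ formed from $(\eta_\theta,p_\theta)$. Let
\[
\check\kappa=\rho_0\int_0^1\frac{s(p_\theta)}{p_\theta\varrho(p_\theta)}\,d\theta=(1+O(\tau))\kappa.
\]
Subtracting the equations \eqref{mom} and $J=\rho_0/\varrho(p)$ for the two solutions, we find the exact identities
\[
\rho_0\pt^2w^i+\check a^l_i\partial_lq+(\check Lw)^i=0,\qquad \partial_l(\check a^l_iw^i)=-\check\kappa q.
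\]
For small $\tau$, the matrix $\check a$ has a bounded inverse. We define $U=\pt w+Bw$ by $\check a^l_iU^i=\pt(\check a^l_iw^i)$, so that $|B|_1\les1$ and $\partial_l(\check a^l_iU^i)=-\pt(\check\kappa q)$. The operator $\check L$ satisfies \eqref{Ltan}, and $\int_\Omega z\cdot\check Lw=\check Q(z,w)$. Multiplying the first identity by $U$ as in Section~\ref{sec5}, we get
\[
\int_\Omega\big(\rho_0|U|^2+\check\kappa q^2\big)+\check Q(w,w)\leq C\int_0^tE_0,\qquad E_0=\|\pt w\|_{X_0}^2+\|w\|_*^2+\int_\Omega\kappa q^2.
\]

Now $\check Q(w,w)=Q(w,w)+O(\tau E_0)$. The second identity shows that $e=\dive_\eta w+sq/p$ satisfies $\|e\|_Y^2\les\tau^2E_0$. Moreover, \eqref{Cauchy} gives $D\pt w^i\times D\eta^i+D\bar v^i\times Dw^i=0$, and so $|\pt\curl_\eta w|\les|Dw|$. From \eqref{coercive} we deduce that $E_0\les\tau E_0+\int_0^tE_0$. Thus $w=0$ if $\tau$ is small. Then $Dq=0$, and $q=0$ because $q$ vanishes on $\Gamma$.
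\end{proof}

\section{Construction of solutions when $s$ is bounded from below}\label{sec8}

In this section, we assume that $\inf s>0$, and the constants need not be uniform in $\varrho$. Let $(\tilde\eta,\tilde h)$ be a regular pair which solves the problem $(\varrho,\mu)$ to infinite order at $t=0$. We call a function \emph{flat} if it vanishes to infinite order at $t=0$.

\begin{Lemma}\label{Lgas}
On some interval $[0,T]$, the problem $(\varrho,\mu)$ has a regular solution which differs from $(\tilde\eta,\tilde h)$ by a flat pair.
\end{Lemma}

We first treat a linear system. Let $\bA\in\cA$ be a field of symmetric, uniformly positive definite operators on $3\times3$ matrices, and consider
\begin{equation}
\pt(\rho_0\pt u)=\dive\big(p_*(\bA Du+b)\big)+\rho_*f.\label{wave}
\end{equation}

\begin{Lemma}\label{Llinear}
If $f,b\in\cA$ are flat, then \eqref{wave} has a unique flat solution with $u,Du\in\cA$.
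\end{Lemma}

\begin{proof}
\textit{Weak solutions}:
We pose \eqref{wave} weakly in the Hilbert space $\mathcal H=\{u\in H^1_{\rm loc}(\Omega):\|u\|_*<\infty\}$, with zero initial data. We test with $\pt u$ and integrate the term containing $b$ by parts in time. This yields
\begin{equation}
\|\pt u(t)\|_{X_0}^2+\|u(t)\|_*^2\les\int_0^t\big(\|f\|_{X_0}^2+\|\pt b\|_Y^2\big).\label{basic}
\end{equation}
We apply the Galerkin method. The approximations are smooth in time and flat. Differentiating their equations in time and using \eqref{basic} and the Gronwall inequality, we bound all their time derivatives in $\mathcal H$. We thus obtain a flat solution $u\in C^\infty_t\mathcal H$, which is unique by \eqref{basic}. Only $f\in C^\infty_tX_0$ and $b\in C^\infty_tY$ have been used.

\smallskip\noindent\textit{Tangential regularity}:
The flow of a spatial field $Z$ consists of diffeomorphisms of $\bar\Omega$. Composition with this flow preserves the form of \eqref{wave}. The new coefficients $\mu$ and $\bA$ depend smoothly in $\cA$ on the flow parameter, because $Z\log p_*$ and $Z\log\rho_*$ belong to $\cA$. The difference quotients of $u$ along the flow therefore solve equations of the type \eqref{wave}. Their sources are controlled by $|f|_1+|\pt u|+|\pt^2u|$ and $|b|_1+|Du|$, and likewise for all time derivatives. Hence $Zu\in C^\infty_t\mathcal H$.

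By induction, $w=Z^\alpha u$ belongs to $C^\infty_t\mathcal H$ for every $\alpha$, and it is a weak solution of \eqref{wave} with sources $f_\alpha$ and $b_\alpha$. With $k=|\alpha|$, we have $|f_\alpha|\les|f|_k+|\pt u|_k$. The source $b_\alpha$ is a linear combination, with fixed coefficients in $\cA$, of the terms
\begin{equation}
Z^\beta b\quad(|\beta|\leq k),\qquad Z^\beta\bA\,DZ^{\beta'}u\quad(|\beta|+|\beta'|\leq k,\ |\beta'|<k).\label{balpha}
\end{equation}

\smallskip\noindent\textit{The normal derivative}:
Let $V=p_*(\bA Dw+b_\alpha)$, and let $q=V\,Dd$ be the corresponding flux. By \eqref{split} and the equation for $w$,
\[
|Dq|\les|\dive V|+|V|_1\les\rho_*\big(|u|_{k+2}+|f|_k+d|b_\alpha|_1\big).
\]
In particular, $q\in H^1(\Omega)$. Its trace vanishes, since all of $C^\infty(\bar\Omega)$ may be used as test functions. In the collar, \eqref{split} shows that $q/p_*$ equals a uniformly positive definite matrix times $\partial_Nw$, up to $O(|w|_1+|b_\alpha|)$. Outside the collar, $|Dw|\les|w|_1$. Hence \eqref{Hardy1} gives, for each $X=X_j$,
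\begin{equation}
\|DZ^\alpha u\|_X\les\big\||u|_{k+2}+|f|_k+|b_\alpha|+d|b_\alpha|_1\big\|_X.\label{flux}
\end{equation}
The constant depends on $\bA$ only through its ellipticity and $\sup|\bA|_1$. By \eqref{balpha} and induction on $k$, we infer that $\||Du|_k\|_X\les1+\||u|_{k+2}\|_X$ for all $k$. Lemma~\ref{Lladder} now shows that $u,Du\in\cA$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lgas}]
\textit{A coercive system}:
Since $\inf s>0$, we may eliminate the pressure by setting $p=\varrho^{-1}(\rho_0/J)$. All derivatives of $\log p$ with respect to $\log\rho$ are bounded. Hence $\log(p/p_*)$ is a smooth function of $\log J$ with values in $\cA$. For an arbitrary $\eta$, we put
\[
\phi=\pt v+\nabla h,\qquad \omega=J^{-1}D\eta\,\omega_0,\qquad \Xi=\curl_\eta v-\omega.
\]
We want $\phi=0$, and we shall solve instead
\begin{equation}
\pt(\rho_0\phi)+J\curl_\eta(p\,\Xi)=0.\label{modified}
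\end{equation}
We have $\pt a^k_i=a^k_j(\delta_{ij}\dive_\eta v-\nabla_iv^j)$ and $\pt p=s^{-1}p\,(\pt\log\mu-\dive_\eta v)$. Thus \eqref{modified} reads
\begin{multline*}
\pt(\rho_0\pt v^i)=\partial_k\Big(pa^k_j\big[\nabla_jv^i+(s^{-1}-1)\delta_{ij}\dive_\eta v\\
-s^{-1}\delta_{ij}\pt\log\mu-\epsilon_{jil}\omega^l\big]\Big).
\end{multline*}
Its principal part has the positive definite form $pJ(|\nabla v|^2+(s^{-1}-1)|\dive_\eta v|^2)$.

We write $\eta=\tilde\eta+\zeta$ and $u=\pt\zeta$. Then \eqref{modified} becomes \eqref{wave}, with
\[
\bA=\bA(t,x,D\zeta),\qquad b=b(t,x,D\zeta),\qquad b(t,x,0)=0.
\]
Here $\bA$ and $b$ are smooth functions of $D\zeta$ near zero with values in $\cA$. The term $\rho_*f$ is the residual of $\tilde\eta$. We have $f\in\cA$ because $D(p_*\cA)\subset\rho_*\cA$, and $f$ is flat because $\phi$ and $\Xi$ are flat for $\tilde\eta$. Composing with a cutoff in the variable $D\zeta$, we may assume that $\bA$ and $b$ are defined for all $D\zeta$, with uniform bounds and uniform ellipticity.

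\smallskip\noindent\textit{Solving the coercive system}:
For $\epsilon>0$, we replace $\zeta=\int_0^tu$ by $\zeta=\int_0^{t-\epsilon}u$, where $u=0$ for negative times. Finitely many applications of Lemma~\ref{Llinear} solve this retarded problem on a fixed interval.

Suppose that $|Du|_m\leq K$ on $[0,T]$ for some $m\geq m_0$, and let $N=2m-6$. For $k=|\alpha|\leq N$, it follows from \eqref{balpha} that
\[
|\pt b_\alpha|\les1+|Du|_k+|D\zeta|_k+|D\pt\zeta|_k.
\]
For $k\leq N-2$, we also have
\[
|b_\alpha|+d|b_\alpha|_1\les1+|Du|_{k-1}+|u|_{k+1}+|D\zeta|_k+|\zeta|_{k+2}.
\]
Here $|Du|_{-1}=0$, and the constants do not depend on $\epsilon$. The first bound, \eqref{basic}, and the Gronwall inequality give $\||u|_N\|_{X_0}\les1$. The second bound, \eqref{flux}, and the Gronwall inequality give, by induction on $k$, the hypothesis of Lemma~\ref{Lladder} for $u$. Therefore $|u|_{m+1}+|Du|_{m+1}\les1$ on $[0,T]$.

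Taking $m=m_0$ and $K=1$, we see that $|Du|_{m_0}\leq Ct$ as long as $|Du|_{m_0}\leq1$. Hence this holds on an interval $[0,T]$ independent of $\epsilon$. By induction on $m$, both $u$ and $Du$ are bounded in $\cA$ on that interval. We let $\epsilon\to0$ along a subsequence and decrease $T$ so that the cutoff is inactive. This produces a regular pair which satisfies \eqref{modified} and differs from $(\tilde\eta,\tilde h)$ by a flat pair.

\smallskip\noindent\textit{Concluding the proof}:
By \eqref{curl}, $\Xi=J^{-1}D\eta\,(Dv^i\times D\eta^i-\omega_0)$, and so $\pt\Xi=\curl_\eta\phi+O(|\Xi|)$. We multiply this equation by $pJ\,\Xi$ and \eqref{modified} by $\phi$. After integration the curl terms cancel, and we obtain
\[
\frac d{dt}\int_\Omega\big(\rho_0|\phi|^2+pJ|\Xi|^2\big)\leq C\int_\Omega\big(\rho_0|\phi|^2+pJ|\Xi|^2\big).
\]
Since $\phi$ and $\Xi$ vanish at $t=0$, they vanish identically.
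\end{proof}

\section{The general case}\label{sec9}

We prove Theorem~\ref{T1} for every problem $(\varrho,\mu)$. In this generality, $T$ also depends on $\sup|\log\mu|_{2m_0}$ and is limited by the interval on which $\mu$ is given, and $M_m$ also depends on $\sup|\log\mu|_{2m}$. For the Euler equations, $|\log\mu|_m$ is controlled by $K_m(0)$.

Suppose first that, for a given law, all admissible data have a local regular solution with the prescribed Taylor series in time. If $K_{m_0}$ is bounded on $[0,T_*)$, then so is every $K_m$, by Proposition~\ref{Papriori} and induction. The solution thus extends to $t=T_*$, and by Borel's lemma its data there are admissible. Hence it can be continued. Moreover,
\begin{equation}
|K_{m_0}(t)-K_{m_0}(t')|\leq\int_{t'}^tK_{m_0+1}\qquad(t'\leq t).\label{FTC}
\end{equation}
As long as $t\leq1$ and $K_{m_0}\leq K_{m_0}(0)+1$, Proposition~\ref{Papriori} gives $K_{m_0+1}\leq M$. The solution therefore exists up to $T=\min\{1,1/M\}$, with the asserted bounds. In view of Lemmas~\ref{Lunique} and~\ref{Lgas}, this proves the theorem when $\inf s>0$.

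It remains to prove local existence for an arbitrary $\varrho\in\EOS$. For $\delta\in(0,1)$, the law $\varrho_\delta(p)=\varrho(p)^{1-\delta}p^{\delta/\gamma_0}$ has $s_\delta=(1-\delta)s+\delta/\gamma_0$. It thus belongs to $\EOS$ and satisfies $\inf s_\delta>0$. Let $(\tilde\eta,\tilde h)$ be as in the definition of admissibility, and set
\[
\mu_\delta=\mu\,\frac{\sR_\delta(\tilde h)}{\sR_\delta(d)}\,\frac{\sR(d)}{\sR(\tilde h)}.
\]
The same pair $(\tilde\eta,\tilde h)$ solves the problem $(\varrho_\delta,\mu_\delta)$ to infinite order at $t=0$. By \eqref{symbols}, the functions $\log\mu_\delta$ are bounded in $\cA$, and $\mu_\delta\to\mu$ pointwise as $\delta\to0$. The corresponding solutions thus exist on a common interval, with every $K_m$ bounded independently of $\delta$. A subsequence converges, together with all derivatives, locally uniformly on $[0,T]\times\Omega$. The limit is a regular solution of the problem $(\varrho,\mu)$ with the prescribed Taylor series. \qed

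\section{Dependence on the equation of state}\label{sec10}

\subsection{The solution near the boundary}
We use coordinates $(\xi,d)$ in the collar. In this section, $i,j\in\{1,2\}$ refer to local coordinates on $\Gamma$. For a regular solution, we decompose
\begin{equation}
\partial_d\eta=J\nu+r^i\partial_i\eta,\qquad \nu=\frac{a^TDd}{|a^TDd|^2}.\label{side1}
\end{equation}
The vector $a^TDd$ is a fixed smooth multiple of $\partial_1\eta\times\partial_2\eta$. Hence $\nu$, the metric $g_{ij}=\partial_i\eta\cdot\partial_j\eta$, and $\lambda=-\nu\cdot\pt^2\eta$ involve only the fields $Z$ applied to $\eta$. We also have $r\in\cA$. Regarding $\omega_0$ as a two-form, we deduce from \eqref{Cauchy} that
\begin{equation}
g_{ij}\pt r^i+\omega_0(\partial_i,\partial_j)r^i=\omega_0(\partial_d,\partial_j)+2J\nu\cdot\partial_jv.\label{side2}
\end{equation}
The momentum equation gives $\partial_dp=\rho_0\lambda+r^i\partial_ip$. Integrating from the boundary, we find
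\begin{equation}
\frac p{p_*}=\mathcal M(\mu\lambda)+\mathcal M\Big(\frac d{\sg(d)}\,r^i\partial_i\frac p{p_*}\Big),\label{side3}
\end{equation}
where
\[
\mathcal Mf(\xi,d)=\int_0^1\frac{d\,\sR(\theta d)}{\sP(d)}f(\xi,\theta d)\,\mathrm d\theta.
\]
The kernel of $\mathcal M$ is positive with integral one. By \eqref{symbols}, its derivatives $(d\partial_d)^k$ are bounded by constant multiples of itself. Thus $\mathcal M$ is bounded on $\cA$ and on $d\cA$, uniformly over $\EOS$. In particular, the last term in \eqref{side3} lies in $d\cA$. Since $p\approx p_*$, it follows that $\lambda\geq c>0$ near $\Gamma$.

\begin{Remark}
Suppose that $\sR(h)$ is a power of $h$ times a positive function which is smooth on $[0,\infty)$. This is the case for \eqref{Tait} and for the incompressible liquid. Then the solutions of the Euler equations with smooth admissible data are $C^\infty$ up to $\Gamma$. Indeed, the kernel of $\mathcal M$ is smooth, and $J$ is a smooth function of $(x,p/p_*)$. Assume that $\eta$ has $k$ normal derivatives in $\cA$, and that $p/p_*$ and $r$ have $k-1$. Then \eqref{side3}, \eqref{side2}, and \eqref{side1} give in turn one more derivative for $p/p_*$, $r$, and $\eta$.
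\end{Remark}

\subsection{Stability}

\begin{Lemma}\label{Lstab}
Let $(\eta,h)$ be a regular solution of the problem $(\varrho,\mu)$ on $[0,T]$. Suppose that $\varrho_n\to\varrho$ in $\EOS$, that $\mu_n\to\mu$ pointwise, and that $\log\mu_n$ is bounded in $\cA$. Consider admissible data for $(\varrho_n,\mu_n)$ which converge pointwise to the data of $(\eta,h)$ and satisfy $\sup_nK^n_m(0)<\infty$ for all $m$. Then for large $n$ the solutions exist on $[0,T]$, and they converge boundedly to $(\eta,h)$.
\end{Lemma}

\begin{proof}
Call $T'\in(0,T]$ \emph{good} if, for large $n$, the solutions exist on $[0,T']$ with $K^n_{m_0}$ bounded independently of $n$. By Section~\ref{sec9}, small times are good. Let $T'$ be good. By Proposition~\ref{Papriori}, every $K^n_m$ is uniformly bounded on $[0,T']$. Compactness and Lemma~\ref{Lunique} then show that $(\eta^n,h^n)$ converges boundedly to $(\eta,h)$ on $[0,T']$. We claim that
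\begin{equation}
\limsup_{n\to\infty}\sup_{[0,T']}K^n_{m_0}\leq K^*,\qquad\text{with $K^*$ independent of $T'$.}\label{claim}
\end{equation}

The functions $\eta^n$, $\nu^n$, $g^n_{ij}$, and $\lambda^n$ converge uniformly, together with all their derivatives $Z^\alpha$. For large $n$, any fixed number of these derivatives is therefore bounded in terms of $(\eta,h)$ alone. In \eqref{side3}, the last term is bounded in $d\cA$ uniformly in $n$, though not in $T'$. Its first $m_0$ derivatives $Z^\alpha$ are thus as small as we wish on a thin collar $\{d<d_1\}$, where $d_1$ depends on $T'$ but not on $n$.

On this collar, \eqref{side3} bounds $|\log(p^n/p^n_*)|_{m_0}$ independently of $T'$, for large $n$. The same is then true of $\log(h^n/d)$ and $\log J^n$ by \eqref{Lag}, of $r^n$ by the linear ordinary differential equation \eqref{side2}, and of $D\eta^n$ by \eqref{side1}. On $\{d\geq d_1\}$, all derivatives converge uniformly to those of $(\eta,h)$. This proves \eqref{claim}.

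As long as $K^n_{m_0}\leq K^*+2$, Proposition~\ref{Papriori} gives $K^n_{m_0+1}\leq M^*$, with $M^*$ independent of $n$ and $T'$. By \eqref{FTC}, \eqref{claim}, and the continuation criterion, $\min\{T,T'+1/M^*\}$ is good. After finitely many steps, we find that $T$ is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By Theorem~\ref{T1} and time reversal, $(\eta,h)$ extends to $[-\tau,T]$ for some $\tau>0$. It is also a solution of the problem $(\varrho_n,\hat\mu_n)$, where
\[
\hat\mu_n=J\,\sR_n(h)/\sR_n(d).
\]
By \eqref{symbols}, $\log\hat\mu_n$ is bounded in $\cA$, and $\hat\mu_n\to\mu$ pointwise. Let $\chi(t)$ be a smooth function equal to $0$ near $-\tau$ and to $1$ for $t\geq0$. We define
\[
\log\mu_n=(1-\chi)\log\hat\mu_n+\chi\log\mu.
\]
The data of $(\eta,h)$ at $t=-\tau$ are admissible for $(\varrho_n,\mu_n)$, with the same Taylor series for all $n$. Lemma~\ref{Lstab} provides solutions on $[-\tau,T]$ which converge boundedly to $(\eta,h)$. For $t\geq0$ we have $\mu_n=\mu$, so there they solve the Euler equations for $\varrho_n$. Their data at $t=0$ prove (1).

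In (2), existence and convergence are a special case of Lemma~\ref{Lstab}. Since $\mu_n$ is now independent of time, \eqref{side3} gives
\[
\pt\log p^n=\pt\log(\lambda^n|_\Gamma)+O(d)
\]
uniformly in $n$, and the same formula holds for the limit. Together with the convergence in the interior, this shows that $\pt\log p^n\to\pt\log p$ uniformly. As $\dive_{\eta^n}v^n=-s_n(p^n)\pt\log p^n$, we obtain \eqref{layer}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pdata}]
The given data are admissible for the gas $p=\rho^{\gamma_0}$. Let $(\eta,h)$ be the corresponding solution on an interval $[-\tau,\tau]$. It solves the problem $(\varrho,\mu)$ with $\mu=J\sR(h)/\sR(d)$. With $\chi$ as above, and $\psi\in C_c^\infty(\mathbb R)$ equal to one near zero, we set
\[
\log\mu_n=\big(1-\chi(t)\psi(nd)\big)\log\mu.
\]
Lemma~\ref{Lstab}, applied from $t=-\tau$, gives solutions $(\eta^n,h^n)$ of the problems $(\varrho,\mu_n)$ which converge boundedly to $(\eta,h)$. For $t\geq0$, they solve the Euler equations near $\Gamma$, where $\mu_n=1$.

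Since $s>0$, the Euler equations can be written as $\pt v=-\nabla h$ and $\pt\log h=-(s\sg)^{-1}\dive_\eta v$. They therefore determine all time derivatives from the data locally in $x$. For the data of $(\eta^n,h^n)$ at $t=0$, these derivatives are smooth in $\Omega$ and agree with those of $(\eta^n,h^n)$ near $\Gamma$. Hence these data are admissible.
\end{proof}

\appendix
\section{Hardy inequalities and a duality estimate}\label{secA}

The following are versions of classical inequalities (cf.~\cite{KMP,CS1}), with constants that are uniform over $\EOS$.

\begin{Lemma}[Hardy inequalities]
We have
\begin{align}
\|q/p_*\|_{X_j}&\les\|Dq/\rho_*\|_{X_j} &&(q\in H^1_0(\Omega),\ 0\leq j\leq\ell+1),\label{Hardy1}\\
\|f\|_{X_{j+1}}&\les\big\||f|_2+|Df|_2\big\|_{X_j} &&(0\leq j\leq\ell).\label{Hardy2}
\end{align}
\end{Lemma}

\begin{proof}
Let $F=|Dq|/\rho_*$ and $\theta\in[0,1]$. Since $\sR$ is nondecreasing and $p_*\approx d\rho_*$, in the collar we have
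\[
\rho_*^{\theta/2}\frac{|q|}{p_*}\les\frac{\rho_*^{\theta/2-1}}d\int_0^d\rho_*F\leq\frac1d\int_0^d\rho_*^{\theta/2}F.
\]
The classical Hardy operator is bounded on $L^2$ and $L^\infty$, which gives \eqref{Hardy1} in the collar. Elsewhere the weights are comparable to one, and the Poincar\'e inequality applies.

For \eqref{Hardy2} with $j<\ell$, we may assume that $f$ vanishes for $d\geq d_0/2$. Let $\sigma=\rho_*^{1-(j+1)/\ell}$ and $W=\int_\epsilon^d\sigma\leq d\sigma$. On each normal segment $(\epsilon,d_0)$, we have $\int\sigma f^2=-2\int Wf\partial_df$. Hence $\int\sigma f^2\leq4\int d^2\sigma|\partial_df|^2$. By \eqref{weights} and the choice of $\ell$, we have $d^2\les\rho_*^{1/\ell}$, and we let $\epsilon\to0$. For $j=\ell$, we use the embedding $H^1((0,d_0);H^2(\Gamma))\subset L^\infty$ in the collar and the Sobolev inequality in the interior.
\end{proof}

\begin{Lemma}[Removing the weight]\label{Lladder}
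Let $N\geq4\ell+6$. Suppose that $\sup_t\||f|_N\|_{X_0}\les1$, and that
\[
\sup_t\big\||Df|_k\big\|_{X_j}\les1+\sup_t\big\||f|_{k+2}\big\|_{X_j}\qquad(k\leq N-2,\ 0\leq j\leq\ell+1).
\]
Then $|f|_{N-4\ell-4}+|Df|_{N-4\ell-6}\les1$.
\end{Lemma}

\begin{proof}
If $|f|_{N-4j}$ is bounded in $X_j$, then so is $|Df|_{N-4j-2}$. For $j\leq\ell$, \eqref{Hardy2} then shows that $|f|_{N-4j-4}$ is bounded in $X_{j+1}$. We iterate up to $j=\ell+1$.
\end{proof}

\begin{Lemma}[Duality estimate]\label{Ldual}
Let $Z$ be one of the spatial fields, and let $c,f,g,Df,Dg\in\cA$. Then
\[
\Big|\int_\Omega\rho_*\,c\,f\,Zg\Big|\les\big\||c|_1\big\|_{L^\infty}\|f\|_*\|g\|_*.
\]
\end{Lemma}

\begin{proof}
If $Z=d\partial_i$, or if $f$ or $g$ is supported in $\{d\geq d_0/4\}$, this follows from the Cauchy--Schwarz inequality. We may thus assume that $Z$ is tangent to the level sets of $d$, and that $f$ and $g$ vanish for $d\geq d_0/2$. For each fixed $d$, the integral of $c\,f\,Zg$ over the level set is bounded by
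\[
C\big\||c|_1\big\|_{L^\infty}\|f\|_{H^{1/2}(\Gamma)}\|g\|_{H^{1/2}(\Gamma)}.
\]
Since $\partial_dp_*=\rho_*$,
\begin{align*}
\int_0^{d_0}\rho_*\|f\|_{H^{1/2}(\Gamma)}^2&=-\int_0^{d_0}p_*\,\partial_d\|f\|_{H^{1/2}(\Gamma)}^2\\
&\leq2\int_0^{d_0}p_*\|\partial_df\|_{L^2(\Gamma)}\|f\|_{H^1(\Gamma)}\les\|f\|_*^2.
\end{align*}
The same bound holds for $g$, and the lemma follows.
\end{proof}

\end{document}
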